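\documentclass[twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\proj}{\mathbb P}
\newcommand{\ra}{\rightarrow}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

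\begin{document}

\title[Sectional genus and boundedness]{Sectional Genus and Boundedness of Normal Polarized Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be an ample line bundle on a normal complex projective variety $X$ of dimension $n$, with no further condition on the singularities. We prove that the pairs $(X,L)$ of given sectional genus $g$ form a bounded family, once scrolls over curves and cones over them are left out. For this we extend to all normal varieties the theorem of Koll\'ar and Matsusaka, which bounds $(X,L)$ in terms of $L^n$ and $K_X\cdot L^{n-1}$ only, and we prove a sharp bound for $L^n$ in terms of $g$. As an application, $mL$ is very ample for all $m$ above a constant which depends only on $n$ and $g$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,L)$ be a {\bf polarized pair}, consisting of a normal complex projective variety of dimension $n\geq 2$ and an ample line bundle. Its two basic invariants are the {\bf degree} $d=L^n$ and the {\bf sectional genus} $g$, given by $2g-2=(K_X+(n-1)L)\cdot L^{n-1}$. A classical problem is to decide whether these numbers confine $(X,L)$ to finitely many algebraic families.

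For smooth $X$ the answer is known. T. Matsusaka proved boundedness when the whole Hilbert polynomial is fixed (\cite{Ma1}), and J. Koll\'ar and Matsusaka showed that it is enough to fix $d$ and $g$ (\cite{KM}). By means of Adjunction Theory, T. Fujita then proved that $g$ alone suffices, provided scrolls over curves are excluded (\cite{Fu2}, Section 13).

Less is known for singular $X$. Matsusaka extended his theorem to rational singularities in \cite{Ma2}. Koll\'ar treated arbitrary normal varieties of dimension at most three, with fixed Hilbert polynomial, in \cite{Ko}. Pairs with $g\leq 1$ have been classified up to birational equivalence by the Minimal Model Program (MMP); see \cite{Fu1}, \cite{Ho} and \cite{An}. Two difficulties appear when the singularities are not rational. Vanishing theorems fail on $X$, and the lower coefficients of the Hilbert polynomial can no longer be computed on a resolution.

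In this paper we solve the problem for all normal varieties, in every dimension. We prove that polarized pairs with bounded $d$ and $g$ form a bounded family (Theorem \ref{two}). We also prove that $d\leq 4g+4$, unless $(d,g)=(9,1)$ or the pair is birationally a scroll (Theorem \ref{degree}). This inequality is sharp, and it holds for every nef and big $L$; for a smooth curve on a surface it is due to R. Hartshorne (\cite{Ha}). Together the two results give Fujita's finiteness theorem with arbitrary normal singularities (Theorem \ref{main}).

The degree bound comes from a $(K_X+(n-\frac32)L)$-MMP with scaling (Section \ref{secdegree}). For boundedness we start from a theorem of C. Birkar (\cite{Bi2}), which provides resolutions $\pi:Y\ra X$ such that the pairs $(Y,\pi^*L)$ are bounded. The main work is to bound the contractions $\pi$. This is not formal, since the morphisms defined by the semiample members of a bounded family of line bundles can be unbounded (Remark \ref{zariski}). We show that they are bounded when the line bundle itself, and not only a multiple, comes from the target (Theorem \ref{models}). The proof is an induction over non-reduced subschemes, based on the semiampleness criterion of Section \ref{seccriterion}.

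As an application we obtain a very ampleness bound which depends only on $n$ and $g$, and which has no exceptions (Corollary \ref{veryample}).

\section{Notation and Preliminaries}

We follow the terminology of \cite{Fu2} and \cite{La}. The ground field is $\C$, except in Section \ref{seccriterion}. Varieties are irreducible and reduced, while schemes need be neither. Line bundles are written additively, and $\proj(\cE)$ parametrizes one-dimensional quotients.

A {\bf quasi-polarized pair} $(X,L)$ is a normal projective variety of dimension $n\geq2$ with a nef and big line bundle. Two such pairs are {\bf birationally equivalent} if the line bundles have isomorphic pull-backs to a common resolution. The integers $d$ and $g$ are defined as above, and they are invariant under this equivalence. A {\bf scroll} is a pair $(\proj(\cE),\cO(1))$, where $\cE$ is a vector bundle on a smooth projective curve. Its sectional genus is the genus of the curve.

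A set of pairs $(Z,L)$, each a projective scheme with a line bundle, is {\bf bounded} if all its members occur among the fibers $(Z_t,L_t)$ of one pair $(\cZ,\cL)$, with $\cZ$ projective over a scheme $T$ of finite type.

\begin{definition}
Let $L$ be a line bundle on a projective scheme $Z$. A {\bf polarized model} of $(Z,L)$ is a projective scheme $X$ with an ample line bundle $A$ and a morphism $\pi:Z\ra X$ such that $\pi_*\cO_Z=\cO_X$ and $L\cong\pi^*A$.
\end{definition}

The polarized model is unique if it exists, since $X$ is the Proj of the section ring of $L$ and $A=\pi_*L$. By Stein factorization, it exists as soon as $L$ is the pull-back of an ample line bundle on some projective scheme. Its existence therefore passes to closed subschemes of $Z$. If a quasi-polarized pair is birationally equivalent to a polarized pair $(X,L)$, then $(X,L)$ is its polarized model.

We will use the following three results.

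\begin{theorem}[\cite{Ho}, Proposition 1.3; \cite{An}, Theorem 5.1]\label{adj}
Let $(X,L)$ be a smooth quasi-polarized pair. Then $K_X+(n+1)L$ is pseudo-effective. If $K_X+(n-1)L$ is not pseudo-effective, then $(X,L)$ is birationally equivalent to a scroll, to $(\proj^n,\cO(1))$, to a quadric, or to a generalized cone over $(\proj^2,\cO(2))$.
\end{theorem}

In the last three cases $g=0$ and $d\leq4$.

\begin{theorem}[\cite{BCHM}; \cite{An}, Proposition 3.6 and Remark 5.6]\label{mmp}
Let $(X,L)$ be a smooth quasi-polarized pair, and let $r>n-2$ be a rational number such that $K_X+rL$ is not pseudo-effective. Then a $(K_X+rL)$-MMP with scaling passes through terminal $\Q$-factorial quasi-polarized pairs $(X_i,L_i)$ and ends with a Mori fiber space. Each step is either a birational equivalence, or the contraction $\varphi$ of a prime divisor $E$ to a smooth point, with $\varphi^*L_{i+1}=L_i+bE$ and $b>0$.
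\end{theorem}

The third one is a special case of Birkar's theorem on the descent of nef divisors to bounded models.

\begin{theorem}[\cite{Bi2}, Theorem 1.2]\label{birkar}
Given $n$ and $v$, there is a constant $c$ with the following property. Let $Y$ be a smooth projective $n$-fold and $M$ a nef Cartier divisor such that $K_Y+M$ is big, of volume less than $v$. Then there are a smooth projective variety $\bar Y$ birational to $Y$, a divisor $\bar M$ and a very ample divisor $H$ on $\bar Y$ such that $M$ and $\bar M$ have the same pull-back to a common resolution, $H^n\leq c$, and $H-\bar M$ is pseudo-effective.
\end{theorem}

\section{Degree and Sectional Genus via MMP with scaling}\label{secdegree}

\begin{theorem}\label{degree}
Let $(X,L)$ be a quasi-polarized pair which is not birationally equivalent to a scroll. Then $d\leq4g+4$ or $(d,g)=(9,1)$.
\end{theorem}

\begin{proof}
We may assume that $X$ is smooth and, by Theorem \ref{adj}, that $K_X+(n-1)L$ is pseudo-effective. The argument below is carried out first for $n=2$; for $n\geq3$ it uses the result for surfaces. Put $r=n-\frac32$ and
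$$\delta(X,L):=4g+4-d=2(K_X+rL)\cdot L^{n-1}+8 .$$
If $K_X+rL$ is pseudo-effective, then $\delta>0$. Otherwise we run the MMP of Theorem \ref{mmp}.

A birational equivalence does not change $d$ and $g$. For a step $\varphi$ of the second kind we have
$$K_{X_i}+rL_i=\varphi^*(K_{X_{i+1}}+rL_{i+1})+aE,\qquad a>0 .$$
Since $\varphi(E)$ is a point and $E\cdot L_i^{n-1}>0$, the integer $\delta$ strictly decreases in this step. As $(d,g)=(9,1)$ gives $\delta=-1$, it is enough to prove the conclusion for the last pair.

We can thus assume that $X$ is terminal and $\Q$-factorial, and that $f:X\ra B$ is a Mori fiber space with $L$ relatively ample and $K_X+\tau L$ numerically trivial over $B$. The divisor $K_X+(n-1)L$ is still pseudo-effective, so
$$n-\tfrac32<\tau\leq n-1\qquad\text{and}\qquad g\geq1 .$$

\smallskip
A) Suppose that $B$ is a point. If $n=2$, then $(X,L)=(\proj^2,\cO(k))$ and $\delta=(k-2)(k-4)$. This is negative only for $k=3$, where $(d,g)=(9,1)$.

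Let $n\geq3$. On a log terminal Fano $n$-fold with $-K_X\equiv\tau L$ and $\tau>n-2$, the system $|L|$ is not empty and its general member is irreducible and log terminal (\cite{Al}, \cite{Am}). Repeating this we reach a log del Pezzo surface with the same $d$ and $g$. It is rational and $g\geq1$, so it is not birationally equivalent to a scroll. The case $n=2$ applies.

\smallskip
If $\dim B>0$, let $F$ be a general fiber, $m=\dim F$ and $k=L^m\cdot F$. Since $\tau>m-1$, Kawamata--Viehweg vanishing gives $\chi(\cO_F)=1$ and $\chi(F,-jL)=0$ for $0<j<m$. Hence
$$\chi(F,tL)=\binom{t+m-1}{m-1}\Big(1+\frac{kt}{m}\Big).$$
It follows that $\tau=m-1+2/k$ and $h^0(F,L)=m+k$. So $(F,L)$ has $\Delta$-genus zero, and $L$ embeds $F$ as a variety of minimal degree (\cite{Fu2}, Section 5). The range of $\tau$ leaves three possibilities for $(m,k)$.

\smallskip
B) Suppose that $(m,k)=(n-1,3)$. If $n\geq3$, a general surface section of the terminal variety $F$ would be smooth, with $K\equiv-\frac53L$ and $K^2=\frac{25}{3}$. So $n=2$, and $X$ is a $\proj^1$-bundle over a curve of genus $b$. From $(K_X+\frac23L)^2=0$ and $K_X^2=8(1-b)$ we get $d=3g+6-9b$. Thus $\delta=g-2+9b$, which is negative only for $(d,g)=(9,1)$.

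\smallskip
C) Suppose that $(m,k)=(n-1,2)$, so that $\tau=n-1$. All fibers have dimension less than $\tau+1$, and under this condition $L$ is $f$-generated by the main theorem of \cite{AW}. Put $\cE=f_*L$. We obtain a finite birational morphism from $X$ onto a divisor $X'\subset\proj(\cE)$, defined by a section $q$ of $\Sym^2\cE\otimes M^{-1}$ for some line bundle $M$ on $B$.

The hypersurface $X'$ is normal. Otherwise it would be singular along a fiber which is a double hyperplane. It would then have a local equation $x_0^2+tx_0\ell+t^2q'$, where $t$ is a parameter on $B$ and $x_0$ is part of a local basis of $\cE$. The element $x_0/t$ would be integral, hence a local section of $f_*L=\cE$, which is absurd. Therefore $X=X'$.

Let $e=\deg\cE$, let $\mu=\deg M$, and let $b$ be the genus of $B$. By adjunction $d=2e-\mu$ and $g-1=e-\mu+2b-2$, so
$$\delta=2e-3\mu+8b .$$
If $\mu<0$, then $\delta\geq d-2\mu>0$. Let $\mu\geq0$. Since $F$ is irreducible and reduced, the generic rank $\rho$ of $q$ is at least $3$. The form $q$ comes from a subbundle $\cE'\subset\cE$ of rank $\rho$, and its discriminant gives $2\deg\cE'\geq\rho\mu$. Moreover $\deg(\cE/\cE')\geq0$, because $\proj(\cE/\cE')\subset X$ and $L$ is nef. Hence $2e\geq3\mu$ and $\delta\geq0$.

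\smallskip
D) Suppose that $(m,k)=(n-2,1)$, so that $n\geq3$ and $\tau=n-1$. A $\Q$-factorial Mori fiber space over a surface contracts no divisor to a point. So $f$ is equidimensional, and $L$ is $f$-generated by \cite{AW}. Locally over $B$, $n-1$ general sections of $L$ define a finite birational morphism to $\proj^{n-2}\times B$, which is an isomorphism by normality. Thus $(X,L)=(\proj(\cE),\cO(1))$ with $\cE$ nef, and $B$ is smooth because $X$ is terminal.

Put $N=\det\cE$. Then $d=N^2-c_2(\cE)\leq N^2$ and $K_X+(n-1)L=f^*(K_B+N)$. So $(B,N)$ is a quasi-polarized surface of sectional genus $g$ with $K_B+N$ pseudo-effective. The case $n=2$ gives $N^2\leq4g+4$ or $(N^2,g)=(9,1)$, and the conclusion for $d$ follows.
\end{proof}

\begin{remark}
The bound is sharp for all $n\geq2$ and $g\geq1$. Cones over $(\proj^1\times\proj^1,\cO(2,g+1))$ have $d=4g+4$, and cones over $(\proj^2,\cO(3))$ have $(d,g)=(9,1)$.
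\end{remark}

\section{A Semiampleness Criterion}\label{seccriterion}

For a nef and big line bundle, semiampleness can be tested on a suitable thickening of the exceptional locus. This principle underlies S. Keel's theorem (\cite{Ke}) and is stated in any characteristic in \cite{Bi1}. We need a version for line bundles which are not big, on schemes which may be reducible and non-reduced. The first step of the proof adapts Y. Kawamata's treatment of nef and abundant divisors (\cite{Ka}).

In this section $k$ is an algebraically closed field of characteristic zero. An {\bf arc} is a morphism from $\Spec k[[t]]$, and its {\bf center} is the image of the closed point. To ramify an arc means to adjoin a root of $t$.

\begin{proposition}\label{criterion}
Let $L$ be a nef line bundle on a projective scheme $Z$ over $k$. Let $S$ be a smooth variety of dimension $\nu$, and let $\cU\subset Z\times S$ be a closed subscheme, flat over $S$ and with connected fibers. Assume that:

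i) the projection $\cU\ra Z$ is \'etale;

ii) the pull-back of $L$ to $\cU$ is trivial;

iii) the image of $\cU$ meets an irreducible component of $Z$ on which $L$ has numerical dimension $\nu$;

iv) $L$ is semiample on every closed subscheme whose support is not all of $Z$.

\noindent Then $L$ is semiample.
\end{proposition}

\begin{proof}
{\it Step 1: a model on which $L$ is a pull-back.}
By flatness every component of $\cU$ dominates $S$, so the assumptions are preserved if $S$ is replaced by a variety \'etale over it. We can therefore assume that $\cU\ra S$ has a section $\sigma$. Choose a smooth projective $\bar S\supset S$ to which both $\sigma:S\ra Z$ and the map to the Hilbert scheme of $Z$ extend. We get a flat family $p:Z'\ra\bar S$ with a section $\sigma$, and a morphism $\mu:Z'\ra Z$. All the fibers of $p$ are connected, being flat limits of connected schemes.

Put $A=\sigma^*\mu^*L$ and $M=\mu^*L-p^*A$. By ii), $M$ has a nowhere vanishing section $u$ on $\cU$ with $\sigma^*u=1$. We claim that $u$ has order zero along every arc $\gamma$ of $Z'$ whose generic point lies in $\cU$.

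Pull the family back by $p\circ\gamma$. After ramifying, the generic points of $\gamma$ and of $\sigma\circ p\circ\gamma$ are joined by a chain of smooth, geometrically connected projective curves mapping to the generic fiber, linked at rational points. Take for each of these curves a regular projective model over $k[[t]]$ which maps to $Z'$. On this model the divisor of $u$ is vertical, and it has non-negative degree on every component of the closed fiber, since $L$ is nef. By Zariski's lemma it is a rational multiple of the closed fiber. So $u$ has the same order along all sections of the model. The claim follows by moving along the chain, as $\sigma^*u=1$.

Let $Y$ be the scheme-theoretic closure of the graph of $u$ in the $\proj^1$-bundle $\proj(M\oplus\cO_{Z'})$. By the claim, $Y$ misses the zero section and the infinity section, so $M$ becomes trivial on $Y$. We keep the names $\mu:Y\ra Z$ and $p:Y\ra\bar S$. Then
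$$\mu^*L\cong p^*A\qquad\text{and}\qquad p^{-1}(S)=\cU .$$
The preimage of every dense open subset of $S$ is schematically dense in $Y$. Since $Y\ra Z'$ is surjective, for each $y\in\bar S$ the set $F_y:=\mu(p^{-1}(y))$ is connected and contains $\mu\sigma(y)$.

The line bundle $A$ is nef, and it is big by iii). Write $aA\sim H+D$, with $H$ very ample and $D$ an effective divisor whose support contains $\bar S\setminus S$. Let $w\in H^0(\bar S,aA)$ be the product of a non-zero section of $H$ with the equation of $D$. We shrink $S$ to $\{w\neq0\}$, and $\cU$ accordingly. Now $A$ has positive degree on every curve which meets $S$.

\smallskip
{\it Step 2: $\mu$ is finite \'etale over a non-empty open set.}
Let $y\in S$ and $y'\in\bar S$, and suppose that $F_{y'}$ meets $F_y$. We show that $F_{y'}\subset F_y$. If not, by connectedness there is an irreducible curve $C\subset F_{y'}$ which meets $F_y$ and is not contained in it. We have $L\cdot C=0$. As $\mu$ is \'etale along $p^{-1}(y)$, the curve $C$ is the image of an irreducible curve $C'\subset Y$ which meets $p^{-1}(y)$. Then $p^*A\cdot C'=0$, so $p(C')=\{y\}$, a contradiction.

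Put $\partial=Y\setminus\cU$. By what we have just seen, if $y\in S$ and $F_y$ meets $\mu(\partial)$, then $y$ lies in
$$p\big(\cU\cap\mu^{-1}(\mu\sigma(\bar S\setminus S))\big).$$
This set has dimension less than $\nu$. Consider the open subset
$$U:=\mu(\cU)\setminus\mu(\partial)$$
of $Z$. Its preimage $\mu^{-1}(U)$ contains $p^{-1}(S_0)$ for a dense open $S_0\subset S$, so it is connected and schematically dense in $Y$. The morphism $\mu^{-1}(U)\ra U$ is proper and \'etale, hence finite \'etale of some degree $e\geq1$.

\smallskip
{\it Step 3: a section which vanishes exactly outside $U$.}
The norm of $p^*w$ is a nowhere vanishing section $N$ of $aeL$ on $U$. We claim that $N$ has positive order along every arc $\gamma$ of $Z$ with generic point in $U$ and center $z\notin U$.

After ramifying, $\gamma$ has exactly $e$ lifts to $Y$, and the order of $N$ is the sum of the orders of $p^*w$ along them. Suppose that this sum is zero. Then all the lifts have their centers in $\cU$, and these $e$ centers are distinct, because $\mu$ is \'etale there. Since $z\notin U$, there is also a point $z'\in\partial$ over $z$. Take an arc $\gamma'$ with center $z'$ and generic point in $\mu^{-1}(U)$. The arc $\mu\circ\gamma'$ lifts through each of the $e$ \'etale points over $z$, and also to $\gamma'$. This gives $e+1$ lifts, which is impossible.

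Let $G$ be the scheme-theoretic closure of the graph of $N$ in $\proj(\cO_Z(aeL)\oplus\cO_Z)$. By the claim, its points over $Z\setminus U$ lie in the zero section. So $q:G\ra Z$ is finite and is an isomorphism over $U$, and $N$ extends to a section on $G$ which vanishes on $q^{-1}(Z\setminus U)$.

Let $\mathfrak a$ be the ideal of $Z\setminus U$. The kernel and the cokernel of $\cO_Z\ra q_*\cO_G$ are killed by some power $\mathfrak a^c$. By the Artin--Rees lemma, $\mathfrak a^b\ra q_*\cO_G$ is injective for large $b$, and its image contains $\mathfrak a^{b+c}q_*\cO_G$. Hence a power of $N$ comes from a global section
$$s\in H^0(Z,\mathfrak a^b(mL)),\qquad\text{and}\qquad\{s\neq0\}=U .$$

\smallskip
{\it Step 4: bounded torsion.}
Call an element torsion if it is killed by a power of $s$. Let $\cB$ be the quotient of $\cO_Z$ by its torsion. We claim that a single power $s^{r_0}$ kills all the torsion of $\bigoplus_{j\geq0}H^1(Z,\cB(jL))$.

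We first prove the same statement on $Y$. The Leray sequences
$$0\ra H^1(\bar S,(p_*\cO_Y)(jA))\ra H^1(Y,j\mu^*L)\ra H^0(\bar S,(R^1p_*\cO_Y)(jA))$$
are compatible with multiplication by $\mu^*s$, viewed as a section of $(p_*\cO_Y)(mA)$. The torsion of the coherent sheaf $R^1p_*\cO_Y$ is killed by a fixed power of $s$. So this power sends every torsion class of the middle terms into the left-hand terms.

By Fujita's vanishing theorem (\cite{La}, Theorem 1.4.35) there is an integer $l$ such that $H^1(\bar S,(p_*\cO_Y)(lH+jA))=0$ for all $j\geq0$. Multiplication by $w^l$ factors through these groups, so it kills the left-hand terms. The section $\mu^*s$ vanishes on $\partial$, which is the zero set of the non-zero-divisor $p^*w$. Hence a fixed power of $\mu^*s$ is divisible by $p^*w^l$. This proves the statement on $Y$.

Since $\mu^*s$ is a non-zero-divisor, the map $\cO_Z\ra\mu_*\cO_Y$ factors through $\cB$. The trace map over $U$, multiplied by some power $s^i$, extends to a homomorphism $\mu_*\cO_Y\ra\cB(imL)$. The composition $\cB\ra\cB(imL)$ is multiplication by $e\,s^i$. As $H^1(Z,(\mu_*\cO_Y)(jL))$ injects into $H^1(Y,j\mu^*L)$, the claim follows.

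\smallskip
{\it Step 5: lifting sections.}
Let $Z_r$ be the zero scheme of $s^r$. Choose $r_1\geq1$ such that $s^{r_1}$ kills the torsion of $\cO_Z$. For $r\geq r_1$ we have exact sequences
$$0\ra\cB((j-r)mL)\xrightarrow{\ s^r\ }\cO_Z(jmL)\ra\cO_{Z_r}(jmL)\ra0 .$$
Take $r=r_0+r_1$. By iv) there is $j\geq r$ such that $jmL$ is globally generated on $Z_r$.

Let $\theta$ be a section of $jmL$ on $Z_r$, and let $\xi\in H^1(Z,\cB((j-r)mL))$ be its coboundary. Then $s^r\xi=0$, so $s^{r_0}\xi=0$ by Step 4. But $s^{r_0}\xi$ is the coboundary of $\theta|_{Z_{r_1}}$, which therefore lifts to $Z$. These lifts generate $jmL$ along $Z\setminus U$, and $s^j$ generates it on $U$.
\end{proof}

\section{Polarized Models in Families}

\begin{proposition}\label{generic}
Let $\cZ$ be a projective scheme over a variety $T$, and let $\cL$ be a line bundle on $\cZ$. Assume that $(Z_t,L_t)$ has a polarized model for all $t$ in a Zariski dense set $T_0$ of closed points. Then $\cL$ is semiample on the geometric generic fiber.
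\end{proposition}

\begin{proof}
Let $k$ be the algebraic closure of $\C(T)$, let $(Z,L)$ be the fiber over $k$, and let $H$ be a relatively ample line bundle. For $j\geq0$ the bundle $j\cL+H$ is ample on the fibers over $T_0$, hence on $Z$. So $L$ is nef.

The assumption is preserved if we replace $T$ by a variety \'etale over it, or $\cZ$ by a closed subscheme. Every closed subscheme of $Z$ is obtained in this way. By Noetherian induction we can thus assume that $Z$ is not empty and that condition iv) of Proposition \ref{criterion} holds. It remains to construct a family $\cU\ra S$ with properties i), ii) and iii).

Changing $T$, we arrange that $\cZ$ is flat over $T$, and that its reduced irreducible components $\cZ_1,\dots,\cZ_q$ are flat with geometrically integral fibers. For $I\subset\{1,\dots,q\}$ let $\cZ^I$ be the scheme-theoretic closure of $\cZ\setminus\bigcup_{i\notin I}\cZ_i$; we assume that these schemes are flat as well. The numerical dimension of $\cL$ on the fibers of $\cZ_i$ is the same over $k$ and over $T_0$. Let $\nu$ be its largest value, attained say for $i=1$.

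\smallskip
{\it Step 1: the fibers of the polarized models.}
Let $t\in T_0$, and let $\pi:Z_t\ra X$ be the polarized model, with $L_t\cong\pi^*A$. Then $W=\pi(Z_{1,t})$ is an irreducible component of $X$, of dimension $\nu$. Put $I=\{i:\pi(Z_{i,t})=W\}$. Choose a non-empty affine open $V\subset X$ which is supported on $W$, misses $\pi(Z_{i,t})$ for $i\notin I$, and has $V_{\red}$ smooth.

By the infinitesimal lifting property there is a retraction $V\ra V_{\red}$. After shrinking $V$, the proper morphism
$$\pi^{-1}(V)\ra V_{\red}$$
is flat. Its fibers $F$ are connected closed subschemes of $Z_t$ which meet $Z_{1,t}$. The bundle $L_t$ is trivial on each of them, since it is pulled back from an Artinian scheme.

We claim that only finitely many Hilbert polynomials $\chi(F,lH)$ occur as $t$ varies in $T_0$. By the projection formula,
$$\chi(Z^I_t,jL_t+lH)=\sum_i(-1)^i\chi\big(X,R^i\pi_*\cO_{Z^I_t}(lH)\otimes\cO_X(jA)\big).$$
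The direct images are supported on $W$. The alternating sum of their lengths at the generic point of $W$ is $\chi(F,lH)$, because $Z^I_t$ and $Z_t$ coincide over $V$. So the coefficient of $j^\nu/\nu!$ on the left is
$$P_I(l)=(A^\nu\cdot W)\,\chi(F,lH).$$
By flatness the polynomial $P_I$ depends only on $I$. Since $A$ is an ample line bundle, $A^\nu\cdot W$ is a positive \emph{integer}. It divides all the values of the non-zero polynomial $P_I$, and the claim follows.

\smallskip
{\it Step 2: spreading out.}
Let $\cH$ be the union of the relative Hilbert schemes of $\cZ/T$ for these finitely many polynomials. It is of finite type. Stratify $\cH_{\red}$ into finitely many smooth varieties so that, over each stratum, the geometric fibers of the universal family are all connected or all disconnected, and the direct image of $\cL$ commutes with base change. Shrink $T$ so that the remaining strata are smooth over $T$.

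Now fix one point $t\in T_0$. The map $V_{\red}\ra\cH_t$ of Step 1 sends a dense open set into one stratum $\cH'$. Take a point $x$ of this open set. Let $h\in\cH'_t$ be its image, $F$ the corresponding subscheme, and $\cI$ the ideal of $F$ in $Z_t$. By flatness of $\pi^{-1}(V)\ra V_{\red}$, the characteristic map
$$\cI/\cI^2\ra T^*_xV_{\red}\otimes\cO_F$$
is an isomorphism. This map is the transpose of the differential
$$T_xV_{\red}\ra T_h\cH_t=\mathrm{Hom}(\cI/\cI^2,\cO_F).$$
So the differential is injective; let $\Theta\subset T_h\cH'_t$ be its image.

Choose a locally closed subvariety $\cS\subset\cH'$ through $h$, smooth over $T$, with $T_h\cS_t=\Theta$. Let $\cU_\cS$ be the universal family over $\cS$, and let $\cI'$ be the ideal of its fiber over $h$ in $\cU_{\cS,t}$. The projection to $Z_t$ induces homomorphisms
$$\Sym(\cI/\cI^2)\ra\bigoplus_{i\geq0}\cI^i/\cI^{i+1}\ra\bigoplus_{i\geq0}\cI'^{\,i}/\cI'^{\,i+1}=\Sym(\Theta^*)\otimes\cO_F .$$
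The first one is surjective and the composition is bijective, so both are bijective. Thus $\cU_{\cS,t}\ra Z_t$ induces an isomorphism of the completions along $F$, and it is \'etale there. By flatness over $T$, the morphism $\cU_\cS\ra\cZ$ is \'etale along $F$ too.

Since $\cU_\cS\ra\cS$ is proper, we can shrink $\cS$ around $h$ so that $\cU_\cS\ra\cZ$ is \'etale. We can also assume that $\cL$ is trivial on $\cU_\cS$, because a trivializing section on $F$ lifts by base change. All the geometric fibers of $\cU_\cS\ra\cS$ are connected, as $F$ is. The image of $\cU_\cS$ is open and meets $\cZ_1$, so it contains the generic point of $\cZ_1$.

Hence the family over a suitable component $S$ of $\cS_k$ satisfies i), ii) and iii). We conclude by Proposition \ref{criterion}.
\end{proof}

\begin{theorem}\label{models}
Take a bounded set of pairs $(Z,L)$, each of which has a polarized model. Then the set of these polarized models is bounded.
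\end{theorem}

\begin{proof}
Let the pairs be the fibers of $(\cZ,\cL)$ over a subset $T_0\subset T$. By Noetherian induction we can assume that $T$ is a variety in which $T_0$ is dense, and we are free to shrink $T$. By Proposition \ref{generic} we can then assume that a multiple of $\cL$ is relatively generated. Let $\Pi:\cZ\ra\cX$ be the Stein factorization of the morphism which it defines over $T$.

Shrink $T$ so that $\cZ$ and all the direct images $R^i\Pi_*\cO_\cZ$ and $R^i\Pi_*\cL$ are flat over $T$. These direct images then commute with restriction to the fibers. So for $t\in T_0$ the pair $(X_t,(\Pi_*\cL)|_{X_t})$ is the polarized model of $(Z_t,L_t)$. The flat sheaf $\Pi_*\cL$ is invertible on such a fiber, hence over a dense open subset of $T$. Over this subset $(\cX,\Pi_*\cL)$ is the required family.
\end{proof}

\begin{remark}\label{zariski}
It would not be enough to assume that $L$ is semiample, as a variant of Zariski's example shows. Blow up twelve points on a smooth plane cubic, let $C$ be the strict transform of the cubic, and let $L$ be the sum of $C$ and the pull-back of a line. Choose the points so that $L|_C$ is torsion of order $m$. These pairs are bounded and $L$ is nef and big. Since $C$ is anticanonical, $H^1(jL-C)=0$ for $j>0$. So $|jL|$ is free exactly when $m$ divides $j$, and $m$ is arbitrary.
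\end{remark}

\section{Boundedness and Applications}

\begin{lemma}\label{birbounded}
Fix $n$, $d_0$ and $g_0$. Every quasi-polarized pair of dimension $n$ with $d\leq d_0$ and $g\leq g_0$ is birationally equivalent to a member of a fixed bounded set of smooth quasi-polarized pairs.
\end{lemma}

\begin{proof}
We can start from a smooth pair $(Y,L)$. The divisor $D=K_Y+(n+2)L$ is big by Theorem \ref{adj}. The Hodge index inequality, applied to Fujita approximations of $D$ (\cite{La}, Theorems 1.6.1 and 11.4.4), gives
$$\vol(D)\leq\frac{(D\cdot L^{n-1})^n}{(L^n)^{n-1}}\leq(2g_0-2+3d_0)^n .$$

Apply Theorem \ref{birkar} with $M=(n+2)L$. Let $\bar L$ be the divisor obtained by pulling $L$ back to a common resolution and pushing it down to $\bar Y$. Then $\bar M=(n+2)\bar L$, so $(\bar Y,\bar L)$ is a smooth quasi-polarized pair birationally equivalent to $(Y,L)$. The numbers $H^n$ and $\bar L\cdot H^{n-1}$ are bounded.

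The divisors $K_{\bar Y}+(n+1)H$ and $K_{\bar Y}+(n+1)H+\bar L$ are globally generated, by Kodaira vanishing and Castelnuovo--Mumford regularity. So $\bar Y$ is embedded with bounded degree, and $\bar L$ is linearly equivalent to a difference of two reduced divisors of bounded degree. Such pairs form a bounded set.
\end{proof}

For smooth $X$ the next theorem is the one of Koll\'ar and Matsusaka (\cite{KM}).

\begin{theorem}\label{two}
Fix $n$, $d_0$ and $g_0$. The pairs $(X,L)$, with $X$ a normal projective variety of dimension $n$ and $L$ an ample line bundle such that $d\leq d_0$ and $g\leq g_0$, form a bounded set.
\end{theorem}

\begin{proof}
Each of them is the polarized model of a member of the bounded set in Lemma \ref{birbounded}. Apply Theorem \ref{models}.
\end{proof}

In particular, only finitely many Hilbert polynomials occur, and the multiplicities and embedding dimensions of the singular points are bounded. Normality is needed here: identifying pairs of points of $X$ changes $\chi(\cO_X)$, but not the two leading coefficients of the Hilbert polynomial.

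\medskip
To remove the condition on the degree we describe the polarized models of scrolls. A {\bf cone over a scroll} is the polarized model of $(\proj(\cE_1\oplus\cO^{\oplus a}),\cO(1))$, where $\cE_1\neq0$ is an ample vector bundle on a smooth curve and $a\geq0$. For $a=0$ this is the scroll itself, and for $\cE_1$ of rank one it is a generalized cone over a curve.

\begin{lemma}\label{cones}
A polarized pair which is birationally equivalent to a scroll is a cone over a scroll.
\end{lemma}

\begin{proof}
The pair is the polarized model of $(\proj(\cE),\cO(1))$, with $\cO(1)$ nef and big. The Harder--Narasimhan filtration gives an exact sequence
$$0\ra\cE_1\ra\cE\ra\cE_0\ra0$$
with $\cE_1\neq0$ ample and $\cE_0$ of degree zero and rank $a$. We can assume $a>0$.

The polarized model of $(\proj(\cE_0),\cO(1))$ is a normal variety of dimension $a-1$. Each fiber $\proj^{a-1}$ maps finitely onto it. The degree of this map is one, since $\cO_{\proj^{a-1}}(1)$ is the pull-back of a line bundle. So the model is $(\proj^{a-1},\cO(1))$, and its sections trivialize $\cE_0$.

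Let $\lambda:\cE\ra\cO$ be a surjection. Since $\cO(1)$ is semiample, for some $m>0$ there is a section of $\Sym^m\cE$ which $\lambda^m$ maps to $1$. Contracting it with $\lambda^{m-1}$ we obtain a section of $\cE$ on which $\lambda$ is not zero. Thus the image of $H^0(\cE)\ra H^0(\cE_0)$ lies in no hyperplane, and the sequence splits.
\end{proof}

\begin{theorem}\label{main}
Fix $n\geq2$ and $g$.

1) The normal polarized pairs of dimension $n$ and sectional genus $g$ which are not cones over scrolls form a bounded set.

2) Every quasi-polarized pair of dimension $n$ and sectional genus $g$ is birationally equivalent either to a scroll or to a member of a fixed bounded set of smooth pairs.
\end{theorem}

\begin{proof}
By Theorem \ref{degree}, a pair which is not birationally equivalent to a scroll has $d\leq4g+5$. So 1) follows from Lemma \ref{cones} and Theorem \ref{two}, and 2) follows from Lemma \ref{birbounded}.
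\end{proof}

The last statement holds also for cones over scrolls, although their degree is unbounded.

\begin{corollary}\label{veryample}
There is an integer $m(n,g)$ with the following property. If $X$ is a normal projective variety of dimension $n$ and $L$ is an ample line bundle of sectional genus $g$, then $mL$ is very ample for every $m\geq m(n,g)$.
\end{corollary}

\begin{proof}
Such an integer exists for any bounded set of polarized pairs. By Theorem \ref{main} we can thus assume that $(X,L)$ is a cone over a scroll, whose base curve has genus $g$. Its section ring is $R[y_1,\dots,y_a]$, where $R_j=H^0(\Sym^j\cE_1)$ and the variables $y_i$ have degree one.

By \cite{Bu}, Theorem 2.1, the map $H^0(E)\otimes H^0(E')\ra H^0(E\otimes E')$ is surjective for vector bundles $E$, $E'$ whose minimal slopes exceed $2g$. The minimal slope of $\Sym^j\cE_1$ is at least $j/n$. Hence $R_iR_j=R_{i+j}$ for all $i,j\geq2gn+1$.

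Let $m\geq4gn+2$. Every integer $j>m$ is a sum of $\lceil j/m\rceil$ integers lying between $2gn+1$ and $m$. It follows that the $m$-th Veronese subring of $R[y_1,\dots,y_a]$ is generated in degree one. So $mL$ is very ample.
\end{proof}

\end{document}
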